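\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\A}{\mathcal{A}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sect}[1]{\par\bigskip\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}
\title{Projections and analytic capacity beyond finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The open half of Vitushkin's conjecture predicts that a planar set with large projections is not removable for bounded analytic functions. We prove a form of it for measures. Suppose that $\mu(B(z,r))=O(r\log^{-\alpha}\frac1r)$ at $\mu$-almost every point, where $\alpha>0$ is arbitrarily small. If the projections of $\mu$ fail to be singular for a set of directions of positive measure, then the support of $\mu$ has positive analytic capacity. We assume no integrability of the projections, no regularity of the set of directions, and no doubling or lower density. The result comes from an inequality for general measures of linear growth: up to a factor $n^\e$, the Menger curvature per unit mass accumulated over $n$ dyadic scales is at most the product of the density of the measure and the density of its projections. Apart from that factor the inequality is sharp.
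\end{abstract}

\noindent{\bf Table of contents}

\medskip\noindent
0. What is proved and what is not\\
I. Good directions and their averages\\
II. Energies\\
III. Complex slopes\\
IV. Curvature creates energy\\
V. How to use superadditivity\\
VI. Splitting the far interaction\\
VII. Rich lines\\
VIII. The stopping scale $w(z)$\\
IX. Estimation of $Z$\\
X. Progressions seldom turn\\
XI. Estimation of $Y$\\
XII. The proof of the Main Theorem

\sect{0. What is proved and what is not}

The analytic capacity $\gamma(E)$ of a compact set $E\subset\C$ is the supremum of $|f'(\infty)|$ over the analytic functions on $\C\setminus E$ bounded by $1$. It vanishes exactly when $E$ is removable for bounded analytic functions. Vitushkin conjectured that this happens if and only if almost all orthogonal projections of $E$ have length zero.

For sets of finite length the conjecture is true. One half follows from the projection theorem of Besicovitch and Calder\'on's theorem. The other half is due to David [Da]. Nazarov, Treil and Volberg [NTV] gave a second proof, and their quantitative $Tb$ theorem led to Tolsa's description [T2] of $\gamma$ in terms of the curvature
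$$
c^2(\mu)=\iiint c(z_1,z_2,z_3)^2\,d\mu(z_1)\,d\mu(z_2)\,d\mu(z_3).
$$
Here $c$ is the reciprocal of the radius of the circle through the three points.

For general sets the conjecture is false [Ma], and a non-removable set may have almost all projections null [JM]. It is not known whether large projections force positive capacity. Chang and Tolsa [CT] proved that they do if $E$ carries a measure whose projections are square integrable over an \emph{interval} of directions. D\k{a}browski and Villa [DV] treated sets with big projections in an interval of directions at every location and scale. Arbitrary sets of directions were handled by D\k{a}browski [D] for \emph{Ahlfors regular} sets. Recent accounts of the problem are in [CDD] and [MU].

Our main result asks of the projections of a measure only that they are not singular.

\st{Main Theorem:} {\it Let $\mu$ be a finite positive measure with compact support in $\C$. Assume that for $\mu$-almost every $z$ there is $\alpha>0$ such that
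$$
\limsup_{r\to0}\frac{\mu(B(z,r))}{r}\,\log^{\alpha}\frac1r<\infty. \eqno(*)
$$
If the orthogonal projections of $\mu$ fail to be singular for a set of directions of positive measure, then some nonzero restriction of $\mu$ has linear growth and finite curvature. In particular, $\gamma(\supp\mu)>0$.}

\medskip
The interesting range is $0<\alpha\le\frac12$, where many removable sets carry measures satisfying $(*)$. By the usual covering argument, the points where $(*)$ fails for all $\alpha$ form a null set for every gauge $r\log^{-\alpha}\frac1r$. So the theorem can also be stated with no assumption on the measure.

\st{Corollary:} {\it Let $\gamma(E)=0$, and let $\mu$ be any finite positive measure on $E$. Then $\mu=\mu_1+\mu_2$, where almost all projections of $\mu_1$ are singular, and $\mu_2$ lives on a set of zero Hausdorff measure for all the gauges $r\log^{-\alpha}\frac1r$, $\alpha>0$.}

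\medskip
Nearly all of the paper is devoted to the quantitative version. We write $z=x+iy$ and parametrize the projections by slopes: $\pi_tz=x-ty$. For $G\subset\C\times[0,1)$, the sets $G_z\subset[0,1)$ and $G^t\subset\C$ are its sections.

\st{Curvature Theorem:} {\it For every $\e>0$ there are $\eta>0$ and $C_\e$ with the following property. Let $0<M\le D$, and let $\mu$ be a positive measure on the unit square with $\mu(B(z,r))\le Mr$ for all discs. Suppose that there is a Borel set $G\subset\C\times[0,1)$ such that

{\rm 1)} $|G_z|\ge1-\eta$ for $\mu$-almost every $z$;

{\rm 2)} for every $t$, the measure $\pi_t(\mu|G^t)$ has density at most $D$.

\noindent Then for all $n\ge1$,
$$
\iiint_{\diam\{z_1,z_2,z_3\}>2^{-n}}c(z_1,z_2,z_3)^2\,d\mu\,d\mu\,d\mu\ \le\ C_\e\,n^\e\,MD\,\|\mu\|.
$$}

The trivial bound is $CnM^2\|\mu\|$, and the four-corner Cantor measure attains it. On the other hand, formula (1) below shows that any measure satisfies the hypotheses with $D=C_\eta nM$, once it is smoothed at scale $2^{-n}$ and a small portion is discarded. Thus only the factor $n^\e$ could be improved. For the four-corner set itself the corresponding sharp exponent was recently obtained, in terms of Favard length, by Marshall and Uriarte-Tuero [MU], following [NPV]. Those proofs rest on the product structure of that set.

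\medskip
Here is the plan. To each window of consecutive scales we attach the $L^2$ energy of the projections of the good part of $\mu$. Making the slope complex shows that a window with a lot of curvature has at least a little energy. The main work is to prove that the energies of adjacent windows \emph{add up}. This could fail only if the fine oscillations in the projections of distant pieces of $\mu$ cancelled each other. A piece without additive structure has a small Fourier transform, and so cannot take part in such cancellation. A piece with additive structure lies near a generalized arithmetic progression, and so has very little oscillation to cancel with.

Several ideas are borrowed. Collecting $L^2$ energy scale by scale goes back to [NPV]. Random lattices and entirely non-homogeneous estimates are in the spirit of [NTV]. Complex directions are familiar from tomography [No], and Section III is an interpolation argument of the Stein--Weiss type. The use of inverse theorems for convolutions of fractal measures was suggested by [Ho] and [DZ].

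We use the following published results.

\smallskip
(A) (Melnikov [Me].) If $\la(B(z,r))\le Kr$ for all discs and $c^2(\la)\le K^2\|\la\|$, then $\gamma(\supp\la)\ge C^{-1}\|\la\|/K$. If $\la$ has bounded density, then $c^2(\la)=6\int|\int\frac{d\la(\zeta)}{\zeta-z}|^2d\la(z)$.

\smallskip
(B) (Tolsa [T1], together with $\gamma\approx\gamma_+$ from [T2].) If $\iint c(z,z_1,z_2)^2d\la(z_1)d\la(z_2)\ge K^2$ at every point $z$ of a compact set $F$, then $\gamma(F)\le C\|\la\|/K$.

\smallskip
(C) (Sanders [Sa].) If $A\subset\Z^2$ is finite and $|A+A|\le K|A|$, $K\ge3$, then $2A-2A$ contains a proper symmetric generalized arithmetic progression of rank at most $C\log^CK$ and size at least $\exp(-C\log^CK)|A|$. We also use the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality, with their usual polynomial bounds [TV].

\smallskip
(D) (C\'ordoba [Co].) The maximal operator over planar rectangles of eccentricity at most $K\ge2$ has norm at most $C\log^CK$ on $L^2(\R^2)$.

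\st{What remains open.} We do not prove that positive Favard length implies positive capacity. Two things separate our result from that statement. First, a set might have large projections that are not witnessed by any single measure. Second, we say nothing about the part $\mu_2$ in the Corollary. That part is covered by the theorems of Besicovitch and Calder\'on when it lives on a set of $\sigma$-finite length, but not in general.

\sect{I. Good directions and their averages}

Until Section XII we keep the hypotheses of the Curvature Theorem. We may assume that $n$ is a large power of $2$. A \emph{scale} is a power of $2$. A \emph{window} is an interval $(\delta,a]$ whose endpoints are scales in $[2^{-n},1]$. A \emph{strip} is always horizontal. The constants in $\lesssim$ are absolute unless a subscript says otherwise.

The letter $L$ stands for any quantity bounded by $C\log^Cn$ with $C$ absolute. We put $H=n^{100}$, and call a quantity \emph{negligible} if it is $O(n^{10}H^{-1}D\|\mu\|)$.

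The set $\{t\in[0,1):|\pi_tv|\le w\}$ has measure $\lesssim w/|v|$. So for $w\ge2^{-n}$,
$$
\frac1w\int_0^1\mu\{\zeta:|\pi_t(\zeta-z)|\le w\}\,dt\lesssim\int\frac{d\mu(\zeta)}{\max(w,|\zeta-z|)}\lesssim nM. \eqno(1)
$$

Put $G^{(2)}=G$. For $i=1$ and then $i=0$, let $G^{(i)}_z$ consist of those $t\in G^{(i+1)}_z$ for which every dyadic interval $J\subset[0,1)$ containing $t$ satisfies $|J\setminus G^{(i+1)}_z|\le|J|/100$. By the maximal inequality, $|G^{(0)}_z|\ge1-10^4\eta$.

For a scale $s$, let $p^{(i)}_s(z,t)$ be the $\mu$-average of $1_{G^{(i)}}(\cdot,t)$ over the dyadic square of side $s$ containing $z$. We abbreviate $p_s=p^{(0)}_s$. Hypothesis 2) gives
$$
\int_{|\pi_tz-u|\le w}p_s^{(i)}(z,t)\,d\mu(z)\le6Dw\qquad(w\ge s,\ u\in\R). \eqno(2)
$$

These averages are martingales, and we need a budget for their changes. Put
$$
\Ent(s)=\sum_{i=0}^2\iint p^{(i)}_s\log p^{(i)}_s\,d\mu\,dt,\qquad \s(\delta,a]=\Ent(\delta)-\Ent(a).
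$$
Since $(\sqrt u-\sqrt v)^2\le u\log\frac uv-u+v$, we have
$$
\iint\Bigl(\sqrt{p^{(i)}_s}-\sqrt{p^{(i)}_{s'}}\Bigr)^2d\mu\,dt\le\s(\delta,a]\qquad(\delta\le s,s'\le a). \eqno(3)
$$
The sum of $\s$ over disjoint windows is at most $2\|\mu\|$.

\sect{II. Energies}

Fix a smooth even $\varphi\ge0$ supported in $[-\frac12,\frac12]$ with integral $1$. Put
$$
k=\varphi*\varphi,\qquad k_w(u)=w^{-1}k(u/w),\qquad\psi_w=k_w-k_{2w},\qquad\chi_r(y)=(1-|y|/r)_+.
$$
Let $\nu$ be the restriction of $\mu$ to a Borel set. For nonnegative weights $f,g$ define
$$
B_{r,w}(f,g)=\int_0^1\!\!\iint\chi_r(y-y')\,k_w(\pi_t(z-z'))\,f(z,t)g(z',t)\,d\nu(z)\,d\nu(z')\,dt,
$$
and write $B_{r,w}(f)=B_{r,w}(f,f)$. Cut the plane into strips $S$ of height $r$, and the line into intervals $I$ of length $w$. By the Cauchy inequality,
$$
B_{r,w}(f)\approx\frac1w\int_0^1\sum_{S,I}\Bigl(\int_{S\cap\pi_t^{-1}I}f(z,t)\,d\nu(z)\Bigr)^2dt. \eqno(4)
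$$
In particular, $B_{r,w}(f)\lesssim B_{a,\delta}(f)$ when $r\le a$ and $w\ge\delta$.

The \emph{energy of $\nu$ in the window} $(\delta,a]$ is
$$
E_\nu(\delta,a]=B_{a,\delta}(p_\delta).
$$
It increases with $\nu$, and it is $\lesssim D\|\nu\|$ by (2).

Suppose that $f$ and $g$ satisfy the bound (2) at width $w$, up to a constant. Then
$$
|B_{r,w}(f)-B_{r,w}(g)|\lesssim\Bigl(\iint(\sqrt f-\sqrt g)^2d\nu\,dt\Bigr)^{1/2}\bigl(D\,B_{r,w}(f+g)\bigr)^{1/2}. \eqno(5)
$$
Indeed, the left side is at most $\iint|f-g|\,U\,d\nu\,dt$, where $U(z,t)\lesssim D$ is the integral of the kernel against $(f+g)\,d\nu$. Now factor $f-g$ and use $U^2\lesssim DU$. From (3)--(5) we get
$$
B_{r,w}(p_s)\lesssim E_\nu(\delta,a]+D\s(\delta,a]\qquad(r\le a,\ \ \delta\le s\le w\le a). \eqno(6)
$$

The next statement is the heart of the paper. Its proof takes Sections VI--XI.

\st{Superadditivity Lemma:} {\it Let $2^{-n}\le\delta<b<a\le1$ be scales, and let $\nu$ be any restriction of $\mu$. Put $\beta=M\|\nu\|+D\s(\delta,a]+n^{-2}D\|\mu\|$. Then
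$$
E_\nu(\delta,a]\ \ge\ E_\nu(\delta,b]+E_\nu(b,a]-L\Bigl(\beta+\sqrt{\beta E_\nu(\delta,a]}\Bigr).
$$}

The point is that $\|\nu\|$ comes with the factor $M$. The large factor $D$ multiplies only quantities that are summable over disjoint windows.

\sect{III. Complex slopes}

\st{Capacity Lemma:} {\it Let $\la$ be a compactly supported positive measure with bounded density, such that $\la(B(z,r))\lesssim Mr$ and $\int|z-\zeta|^{-1}d\la(\zeta)\lesssim nM$ for all $z,r$. Let $\phi_t$ be the density of $\pi_t\la$, and let $\Lambda\ge1$. If
$$
(\la\times dt)\{(z,t):0\le t<1,\ \phi_t(\pi_tz)>\Lambda M\}\lesssim\eta\|\la\|,
$$
then $\gamma(\supp\la)\gtrsim_\eta n^{-C\sqrt\eta}\|\la\|/(\Lambda M)$.}

\st{Proof:} The densities $\phi_t$, $t\in\R$, are uniformly bounded. Let $g(z,\cdot)$ be the outer function in the upper half-plane with
$$
|g(z,t)|^2=\min\bigl(1,\ \Lambda M/\phi_t(\pi_tz)\bigr).
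$$
Then $\pi_t(|g(\cdot,t)|^2\la)$ has density at most $\Lambda M$ for almost every real $t$. For bounded $h_1,h_2$ consider the analytic function
$$
\Psi(\tau)=\iint\frac{g(z,\tau)h_1(z)\,g(z',\tau)h_2(z')}{(x-x')-\tau(y-y')}\,d\la(z)\,d\la(z'),\qquad\operatorname{Im}\tau>0.
$$
For fixed $y\ne y'$ the kernel is a convolution in $x$ with multiplier
$$
\pi i\,\bigl(\sgn(y-y')-\sgn\xi\bigr)\,e^{-2\pi i\xi\tau(y-y')},
$$
whose modulus is at most $2\pi$. So $\Psi$ is bounded. By dominated convergence, its boundary value at almost every $t$ is given by the same multiplier with $\tau=t$. The term with $\sgn\xi$ pairs the projections $\pi_t(gh_j\la)$ through the Hilbert transform. The term with $\sgn(y-y')$ is at most $\pi$ times the scalar product of the projections $\pi_t(|gh_j|\la)$. Hence
$$
|\Psi(t)|\le2\pi\prod_{j=1,2}\|\pi_t(|gh_j|\la)\|_2\le2\pi\Lambda M\|h_1\|_{L^2(\la)}\|h_2\|_{L^2(\la)}.
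$$

By the maximum principle the same bound holds at $\tau_0=\frac12+i\sqrt\eta$. Put $\la'=|g(\cdot,\tau_0)|^2\la\le\la$. We have shown that the Cauchy operator has norm at most $2\pi\Lambda M$ for the image of $\la'$ under the real-linear isomorphism $z\mapsto x-\tau_0y$. Such a map changes the curvature of each triple by a bounded factor. So (A) gives first $c^2(\la')\lesssim_\eta(\Lambda M)^2\|\la'\|$, and then $\gamma(\supp\la)\gtrsim_\eta\|\la'\|/(\Lambda M)$.

It remains to bound $\|\la'\|$ from below. Let $\varpi$ be harmonic measure at $\tau_0$. Its density is at most $\eta^{-1/2}$, and $\varpi(\R\setminus[0,1))\lesssim\sqrt\eta$. So the set where $|g|<1$ has $\la\times\varpi$ measure $\lesssim\sqrt\eta\|\la\|$. Also
$$
\int\phi_t(\pi_tz)\,d\varpi(t)\lesssim_\eta\int\frac{\phi_t(\pi_tz)}{1+t^2}\,dt=\int\frac{|y-y'|}{|z-z'|^2}\,d\la(z')\lesssim nM.
$$
Using $\log u\le\log n+u/n$, we obtain
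$$
\int\log|g(z,\tau_0)|^{-2}\,d\la(z)\le(C\sqrt\eta\log n+C_\eta)\|\la\|.
$$
Jensen's inequality gives $\|\la'\|\gtrsim_\eta n^{-C\sqrt\eta}\|\la\|$. \hfill$\square$

\sect{IV. Curvature creates energy}

For a window $I$ put
$$
V_I(z)^2=\iint_{\max(|z-z_1|,|z-z_2|)\in I}c(z,z_1,z_2)^2\,d\mu(z_1)\,d\mu(z_2).
$$
This is additive in $I$. Since $c\le2/\diam$, we have $V_{(s,2s]}\lesssim M$. We also need the standard estimate
$$
|V_{(s,a]}(z)-V_{(s,a]}(z')|\lesssim M\qquad(|z-z'|\le2s). \eqno(7)
$$
To check it, regard $V$ as a norm in $L^2(\mu\times\mu)$. The pairs $(z_1,z_2)$ with a point in $B(z,10s)$ contribute $O(M)$ to either norm, again because $c\le2/\diam$. So do the pairs lying in only one of the two domains of integration. For the remaining pairs, the formula $c=2\dist(z,\text{line }z_1z_2)/(|z-z_1||z-z_2|)$ gives $|c(z,z_1,z_2)-c(z',z_1,z_2)|\lesssim s/(|z-z_1||z-z_2|)$. This function has norm $O(M)$ there.

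\st{Window Lemma:} {\it Let $\Lambda\ge1$ and $K=C_\eta\Lambda n^{C\sqrt\eta}$ with sufficiently large constants. For every window $I$ there are sets $A_I$ and $N_I$ such that
$$
E_{\mu|A_I}(I)\ge\Lambda M\mu(A_I),\qquad\mu(N_I)\le n^{-2}\|\mu\|,
$$
and $V_I\lesssim KM\log n$ outside $A_I\cup N_I$.}

\st{Proof:} Let $I=(\delta,a]$. For $j\ge1$ let $A^j$ be the union of the dyadic squares of side $\delta$ at whose centers $V_I>jKM$. If $\mu(A^j)\ge2\mu(A^{j+1})$ for all $j\le2\log_2n$, take $A_I=\emptyset$ and $N_I=A^{2\log_2n+1}$. Otherwise choose $j\le2\log_2n$ with $\mu(A^j)<2\mu(A^{j+1})$, and take $A_I=A^{j+1}$, $N_I=\emptyset$. By (7), only the energy bound in this second case needs proof.

Let $Q$ be a dyadic square of side $a$, and let $F_Q$ be the closure of $A_I\cap Q$. For $z\in F_Q$ let $s\ge\delta$ be the largest scale with $V_{(s,a]}(z)>(j+\frac13)KM$. By (7), the closed disc $B(z,s)$ lies in $A^j$. By the maximality of $s$, we have $V_{(\delta,s]}(z)\ge KM/2$. So (B) gives
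$$
\gamma(F_Q)\lesssim\frac{\mu(A^j\cap5Q)}{KM}. \eqno(8)
$$

Let $\la_Q$ be the measure $\mu|A_I\cap Q$ spread uniformly over each dyadic square of side $\delta$. Let $\phi_t$ and $\phi_t^0$ be the densities of $\pi_t\la_Q$ and of $\pi_t(p_\delta(\cdot,t)\la_Q)$. Put $E_Q=\int_0^1\|\phi^0_t\|_2^2\,dt$. By (4), $\sum_QE_Q\le C_1E_{\mu|A_I}(I)$.

Call $Q$ \emph{poor} if $E_Q\le2C_1\Lambda M\|\la_Q\|$, and consider such a square. The lines on which $\phi_t^0<\phi_t/2$ carry $\la_Q\times dt$ mass at most $2\iint(1-p_\delta)\,d\la_Q\,dt\lesssim\eta\|\la_Q\|$. The other lines on which $\phi_t>\Lambda M/\eta$ carry mass at most $4\eta E_Q/(\Lambda M)\lesssim\eta\|\la_Q\|$. So the Capacity Lemma applies with $\Lambda/\eta$ in place of $\Lambda$. Comparing it with (8), we get $\|\la_Q\|\le\mu(A^j\cap5Q)/100$ by the choice of $K$.

Thus the poor squares carry at most half of $\mu(A_I)$. The other squares supply the required energy. \hfill$\square$

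\sect{V. How to use superadditivity}

We now deduce the Curvature Theorem from the Superadditivity Lemma. The windows of generation $i$ are
$$
\bigl(2^{-(j+1)2^i},\,2^{-j2^i}\bigr],\qquad0\le j<n2^{-i}.
$$
They form a binary tree with root $(2^{-n},1]$.

Fix a generation $i_0$, and let $m=\sum\mu(A_I)$, summed over its windows. To each window of generation $i\ge i_0$ attach the restriction of $\mu$ to the union of the sets $A_I$ of its subwindows of generation $i_0$. Let $S_i$ be the sum of the corresponding energies over generation $i$.

In each generation the numbers $\beta$ add up to at most $C\beta_0$, where $\beta_0=Mm+D\|\mu\|$. Since energy increases with the measure, the Superadditivity Lemma gives
$$
S_i\le S_{i+1}+L\bigl(\beta_0+\sqrt{\beta_0S_{i+1}}\bigr),\qquad\text{so}\qquad\sqrt{S_i}\le\sqrt{S_{i+1}}+L\sqrt{\beta_0}.
$$
At the root, $S\lesssim D\|\mu\|$. There are at most $\log_2n$ steps, and hence
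$$
\Lambda Mm\le S_{i_0}\le L\,(Mm+D\|\mu\|).
$$
This $L$ does not depend on $\Lambda$. Choosing $\Lambda=2L$, we get $m\le D\|\mu\|/M$ for every $i_0$.

Let $N(z)$ be the number of windows $I$ in the tree with $z\in A_I\cup N_I$. We have just seen that $\int N\,d\mu\lesssim(D/M)\|\mu\|\log n$. Starting from the root, split a window whenever it is one of these $N(z)$ windows and is not a leaf. We end with at most $N(z)+1$ windows, on each of which $V_I(z)\lesssim KM\log n$. Therefore
$$
\int V_{(2^{-n},1]}^2\,d\mu\lesssim K^2MD\|\mu\|\log^3n\le C_\e n^\e MD\|\mu\|,
$$
provided that $\eta$ is small enough in terms of $\e$. The triples of diameter greater than $1$ contribute $O(M^2\|\mu\|)$. This proves the Curvature Theorem.

\sect{VI. Splitting the far interaction}

Fix $\delta,b,a,\nu$ as in the Superadditivity Lemma. Write $\s=\s(\delta,a]$ and $\EE=E_\nu(\delta,a]+D\s$. An error is \emph{acceptable} if it is at most $L(\beta+\sqrt{\beta\EE})$. Put
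$$
\Gamma_w=B_{a,w}-B_{b,w},\qquad\chi=\chi_a-\chi_b.
$$
Note that $0\le\chi(y)\le\min(1,|y|/b)$. Since $B_{b,b}(p_b)\lesssim M\|\nu\|$, we have to show that $\Gamma_\delta(p_\delta)\ge\Gamma_b(p_b)$ up to an acceptable error.

We go from $b$ to $\delta$ through the scales $\rho_0=b$, $\rho_1=b/H^4$, $\rho_{j+1}=H^3\rho_j^2/b$, cutting the last step off at $\delta$. There are $O(\log n)$ steps. So it is enough to prove
$$
\Gamma_\om(p_\om)\ge\Gamma_\rho(p_\rho)-\text{(acceptable error)} \eqno(9)
$$
when $\delta\le\om<\rho\le b$ and the step is either \emph{short}, meaning $\rho/\om\le H^4$, or \emph{deep}, meaning $\rho^2/\om\le b/H^3$.

Put $q=p_\rho$ and $f=\min(p_\om,q)$. Then $\Gamma_\om(p_\om)\ge\Gamma_\om(f)$, and $|\Gamma_\rho(f)-\Gamma_\rho(q)|$ is acceptable by (3), (5) and (6).

We will choose a stopping scale $w(z)\in[\om,\rho]$ that does not depend on $t$. For a short step, simply $w(z)=\om$. With $w_*=\min(w(z),w(z'))$, we have
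$$
\Gamma_\om(f)-\Gamma_\rho(f)=Y+Z(f),
$$
where
\begin{align*}
Y&=\int_0^1\!\!\iint\chi(y-y')\,(k_{w_*}-k_\rho)(\pi_t(z-z'))\,f(z,t)f(z',t)\,d\nu\,d\nu\,dt,\\
Z(f)&=\int_0^1\!\!\iint\chi(y-y')\,(k_\om-k_{w_*})(\pi_t(z-z'))\,f(z,t)f(z',t)\,d\nu\,d\nu\,dt.
\end{align*}
For a short step $Z(f)=0$. For a deep step, the inequality $f\le q$ gives
$$
Z(f)\ge Z(q)-\bigl[\Gamma_\om(q)-\Gamma_\om(f)\bigr].
$$
So (9) follows from three facts.

\smallskip
1) For a deep step, $\Gamma_\om(q)-\Gamma_\om(f)$ is acceptable (Section VII).

2) For a deep step, $Z(q)$ is negligible (Section IX).

3) For every step, $|Y|$ is acceptable (Section XI).

\smallskip
For the first two we need to freeze the weights on intervals of slopes. Put $q^{(i)}=p^{(i)}_\rho$. For a dyadic interval $J\subset[0,1)$ and $i=0,1$, let $q_J^{(i)}(z)$ be the $\mu$-proportion of points $\zeta$ with $J\cap G^{(i)}_\zeta\ne\emptyset$ in the dyadic square of side $\rho$ containing $z$. Clearly $q^{(i)}(z,t)\le q^{(i)}_J(z)$ for $t\in J$. In the other direction, the definition of $G^{(i)}$ and Chebyshev's inequality show that for any finite positive measure $\la$,
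$$
\int q^{(i+1)}(z,t)\,d\la(z)\ge\frac12\int q_J^{(i)}\,d\la\quad\text{for all $t\in J$ outside a set of measure $|J|/50$.} \eqno(10)
$$

\sect{VII. Rich lines}

The weight $q$ satisfies (2) only down to the width $\rho$. At the width $\om$ some lines may carry a great deal of $q\nu$. Such lines have small total mass, but we must show that they also contain few far pairs.

Write $q=q'+q''$, where $q''=q\cdot1_{\{q>2p_\om\}}$. By (3), $\iint q''d\nu\,dt\lesssim\s$ and $\iint(\sqrt{q'}-\sqrt f)^2d\nu\,dt\lesssim\s$. Since $q'\le2p_\om$, the difference $\Gamma_\om(q')-\Gamma_\om(f)$ is acceptable by (5) and (6), and $\Gamma_\om(q',q'')\lesssim D\s$ by (2). So fact 1) reduces to the following.

\st{Rich Lines Lemma:} {\it For a deep step, $\Gamma_\om(q'')\le LD\s+\text{\rm(negligible)}$.}

\st{Proof:} {\bf Discarding some pairs.} Pairs with $|y-y'|\le b/H$ have $\chi\le1/H$, so they are negligible by (1). For the others we replace $\chi$ by $1$.

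Take a randomly shifted dyadic system of strips of heights at most $8$. With probability at least $\frac12$, the smallest strip $S$ containing a given pair has height $r\le8|y-y'|$. So, losing a factor of $2$, we may fix one system and keep only such pairs. The points $z,z'$ lie in different halves $S',S''$ of $S$. We have $r\ge b/H\ge4\rho$, and there are $O(n)$ relevant strips through each point. For each pair,
$$
\int_0^1k_\om(\pi_t(z-z'))\,dt\le8/r. \eqno(11)
$$

If a pair contributes at all, then $\pi_{t_*}z=\pi_{t_*}z'$ for some $t_*\in[-1,2]$. Call the pair \emph{thin} if the set $\{\zeta:|\pi_{t_*}(\zeta-z)|\le\rho\}$ meets one of the halves of $S$ in $\nu$-mass less than $M\rho/H$. Fix $z$ and $S$, and cut $[-1,2]$ into intervals of length $\rho/r$. For each interval, the partners $z'$ whose slope $t_*$ lies in it and whose own half is thin have total mass at most $M\rho/H$. By (11) and symmetry, the thin pairs contribute $\lesssim nM\|\nu\|/H$. We discard them too.

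\st{Stopping in the slope.} For $z\in S$ and a dyadic interval $J$ with $w:=|J|r\ge\om$, put
$$
T=T(z,S,J)=\{\zeta\in S:|\pi_t(\zeta-z)|\le w\text{ for some }t\in J\}.
$$
On $T$ we have $|\pi_t(\zeta-z)|\le2w$ for \emph{all} $t\in J$. Call $J$ \emph{heavy} for $(z,S)$ if $\int_Tq^{(1)}_Jd\nu>1000Dw$. By (10) and (2), this forces $w<\rho$.

Fix $(z,t)$, and consider the strips $S\ni z$ for which $t$ lies in no heavy interval. Take the largest of them, and the interval $J\ni t$ with $|J|r=\om$. Since $J$ is not heavy, the integral of $k_\om(\pi_t(z-z'))q''(z',t)\,d\nu(z')$ over this whole strip is $\lesssim D$. So all these strips together contribute $\lesssim D\iint q''d\nu\,dt\lesssim D\s$.

We are left with the triples $(z,S,J)$, $z\in S'$, in which $J$ is a maximal heavy interval and at least one non-thin pair contributes. By (11), such a triple contributes at most
$$
\frac8r\,q^{(0)}_J(z)\int_{T\cap S''}q_J^{(0)}\,d\nu \eqno(12)
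$$
to the integral in $d\nu(z)$. Put $m_t=q^{(1)}(\cdot,t)\nu$, and let $I_z=(\pi_tz-3w,\pi_tz+3w)$. Applying (10) three times, we find $J^*\subset J$ with $|J^*|\ge|J|/2$ such that (12) is at most
$$
CD\int_{J^*}q^{(1)}(z,t)\,h_S(z,t)\,dt,\qquad\text{where}\quad h_S(z,t)=\frac{m_t(S''\cap\pi_t^{-1}I_z)}{Dw},
$$
and such that for $t\in J^*$,
$$
\int_{\pi_t^{-1}I_z}q^{(2)}(\cdot,t)\,d\nu\ge80D|I_z|. \eqno(13)
$$
The grandparent of $J$ is not heavy, so also
$$
m_t(S\cap\pi_t^{-1}I_z)\lesssim Dw. \eqno(14)
$$
For given $(z,S,t)$ there is at most one such $J$. Put $h_S(z,t)=0$ if $t$ lies in no $J^*$. We have to estimate $D\int\sum_S\int h_S\,dm_t\,dt$.

\st{The set of rich lines.} Let $\Omega_t$ be the union of all open intervals of length at least $2\om$ that satisfy (13). A finite family of intervals has a subfamily with the same union and overlap at most $2$. So each component $U$ of $\Omega_t$ has $q^{(2)}\nu$-mass at least $40D|U|$ above it. By (2), it follows that $|U|\le2\rho$, and that the $p_\om^{(2)}\nu$-mass above $U$ is at most a tenth of the $q^{(2)}\nu$-mass. Using $u\le2v+2(\sqrt u-\sqrt v)^2$ and (3), we get
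$$
\int_0^1m_t(\pi_t^{-1}\Omega_t)\,dt\lesssim\s. \eqno(15)
$$

Fix $t$, $U$ and $S$. Let $m',m''$ be the $m_t$-masses of $S'$ and $S''$ above $U$. By (14), $h_S\lesssim1$. By (14) and the same covering argument, the part of $S'$ above $U$ where $h_S>\kappa$ has $m_t$-mass $\lesssim m''/\kappa$. Integrating in $\kappa$, and then exchanging the two halves, we obtain
$$
\int_{\pi_t^{-1}U}h_S\,dm_t\lesssim\min(m',m'')\log H+(m'+m'')/H. \eqno(16)
$$
The last term gives a negligible total.

Let $U^+$ be the $10\rho$-neighborhood of $U$. The \emph{weight} of a strip is its $\nu$-mass above $U^+$. Since we discarded the thin pairs, both halves of every strip that contributes to (16) have weight at least $M\rho/H$.

Suppose that $\nu(\pi_t^{-1}U^+)\le HM\rho$. Then a point can lie in the half of smaller weight for only $O(\log H)$ contributing strips, because the weight at least halves each time. Hence
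$$
\sum_S\min(m',m'')\lesssim m_t(\pi_t^{-1}U)\log H.
$$
By (15), such components contribute $\lesssim D\s\log^2H$. By (1), the pairs $(z,t)$ lying above the other components have $\nu\times dt$ measure $\lesssim n\|\nu\|/H$. Since $\sum_Sh_S\lesssim n$, their contribution is negligible. \hfill$\square$

\sect{VIII. The stopping scale $w(z)$}

Let the step be deep. A \emph{cell} is a maximal dyadic square $P$ with side $\ell(P)\in[\om,\rho]$ and $\nu(P)\ge M\ell(P)/H$. Outside the cells put $w(z)=\om$.

Fix the integer $L_0=\lceil\log^{C_2}n\rceil$, where $C_2$ is a large absolute constant. Let $P$ be a cell of side $\ell$. A Borel set $X\subset P$ is a \emph{structured piece at scale} $w$ if

\smallskip
1) $\nu(X)\ge e^{-L_0}M\ell$;

2) $X$ lies within distance $2w$ of a translate of a proper symmetric progression $\A\subset w\Z^2\cap B(0,4\ell)$ of rank at most $L_0$ and size $|\A|\le e^{L_0}\ell/w$.

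\smallskip
We go through the scales $w=\om,2\om,\dots,\ell/2$, \emph{finest first}. At scale $w$ we remove structured pieces from what is left of $P$ for as long as we can, and put $w(z)=w$ on them. On the final remainder we put $w(z)=\ell$. In all, $O(e^{L_0})$ pieces are removed from $P$.

For $\om\le w<\ell$, let $\nu_{P,w}$ be the restriction of $\nu$ to $\{z\in P:w(z)>w\}$. That set contains no structured piece at scale $w$.

\st{Fourier Lemma:} {\it For all $t\in[0,1)$ outside a set of measure $H^{-3}$,
$$
|\wh{\pi_t\nu_{P,w}}(\xi)|\le H^{-3}\nu(P)\qquad\text{whenever}\quad H^{-3}\le w|\xi|\le H^3.
$$}

\st{Proof:} Suppose not, and put $\la=\nu_{P,w}$. In this proof $K$ denotes various fixed powers of $n$.

The function $|\wh\la|$ is $C\ell\nu(P)$-Lipschitz. So for each exceptional $t$ we have $|\wh\la(\xi,-t\xi)|\ge M\ell/K$ on an interval of length $1/(K\ell)$ inside $\{H^{-3}\le w|\xi|\le2H^3\}$. The Jacobian of $(\xi,t)\mapsto(\xi,-t\xi)$ is $|\xi|$. Thus
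$$
\frac{(M\ell)^4}{Kw\ell}\le\int_{|\zeta|\le3H^3/w}|\wh\la(\zeta)|^4\,d\zeta\lesssim\frac{H^6}{w^2}\,\la^{\otimes4}\{|z_1+z_2-z_3-z_4|\le w\}.
$$
For $v\in w\Z^2$ let $\la_v\lesssim Mw$ be the mass of the dyadic square of side $w$ with lower left corner $v$. By the Cauchy inequality,
$$
\sum_{v_1+v_2=v_3+v_4}\la_{v_1}\la_{v_2}\la_{v_3}\la_{v_4}\ge K^{-1}M^4\ell^3w.
$$
The terms with some $\la_{v_j}<\kappa Mw$ add up to $O(\kappa M^4\ell^3w)$. So, for a suitable $\kappa=1/K$, the set $A=\{v:\la_v\ge\kappa Mw\}$ has at least $K^{-1}(\ell/w)^3$ additive quadruples. It has at most $K\ell/w$ elements.

By Balog--Szemer\'edi--Gowers there is $A'\subset A$ with $|A'|\ge\ell/(Kw)$ and $|A'+A'|\le K|A'|$. Let $\A\subset2A'-2A'$ be the progression given by (C). By Pl\"unnecke--Ruzsa, $|\A|\le|A'+\A|\le K|A'|$. Some translate of $\A$ therefore contains at least $|\A|/K\ge\exp(-C\log^Cn)\,\ell/w$ points of $A'$. The corresponding squares give a structured piece inside $\{w(z)>w\}$, if $C_2$ is large. This is a contradiction. \hfill$\square$

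\sect{IX. Estimation of $Z$}

The weight $q(\cdot,t)$ is constant on each cell. So $Z(q)$ is the sum, over the scales $w\ge\om$ and the pairs of cells $P,P'$ of side greater than $w$, of
$$
\int_0^1q(P,t)q(P',t)\iint\chi(y-y')\,\psi_w(\pi_t(z-z'))\,d\nu_{P,w}(z)\,d\nu_{P',w}(z')\,dt. \eqno(17)
$$
There are at most $n$ scales, so we fix $w$. Let $\Delta$ be the difference of the heights of the centers $z_P,z_{P'}$. The pairs with $|\Delta|\le b/H$ have $\chi\lesssim1/H$ and are negligible by (1). For the other pairs, since the step is deep,
$$
\rho^2/|\Delta|\le\om/H^2. \eqno(18)
$$
Only slopes with $|\pi_t(z_P-z_{P'})|\lesssim\rho$ matter in (17). We cover them by $O(1)$ dyadic intervals $J$ of length $\approx\rho/|\Delta|$. Over the pairs for which such slopes exist, (1) gives
$$
\sum\frac{\nu(P)\nu(P')}{|\Delta|}\lesssim nM\|\nu\|. \eqno(19)
$$

Call $t$ \emph{regular} for $P$ if the conclusion of the Fourier Lemma holds and
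$$
\iint_{P\times P}k_w(\pi_t(z-z'))\,d\nu\,d\nu\le HM\nu(P).
$$
By (1), the irregular slopes have measure $\lesssim n/H$.

\st{Case 1: some $t_0\in J$ is regular for both cells.} For $t\in J$, $z\in P$, $z'\in P'$,
$$
\pi_t(z-z')=\pi_{t_0}(z-z')-(t-t_0)\Delta+O(\rho^2/|\Delta|).
$$
In other words, as $t$ runs over $J$ the two projections slide past each other without changing shape. Drop the last term, and replace $\chi(y-y')$ by $\chi(\Delta)$. By (18), this costs $O(H^{-2}\nu(P)\nu(P')/|\Delta|)$. What remains of the integral over $J$ is at most
$$
|\Delta|^{-1}\|\psi_w*g*g'\|_1,
$$
where $g=\pi_{t_0}\nu_{P,w}$ and $g'$ is the reflection of $\pi_{t_0}\nu_{P',w}$.

Say $\ell(P')\le\ell(P)$. Since $\wh\psi_1$ is a Schwartz function vanishing at $0$, regularity for $P'$ gives
$$
|\wh\psi_w(\xi)\wh{g'}(\xi)|\lesssim H^{-3}\nu(P')(1+w^2\xi^2)^{-1}\qquad\text{for all }\xi.
$$
Counting masses of intervals as in (4), we see that regularity for $P$ gives
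$$
\int(1+w^2\xi^2)^{-2}|\wh g(\xi)|^2\,d\xi\lesssim HM\nu(P).
$$
The convolution is supported in an interval of length $\lesssim\ell(P)\le H\nu(P)/M$. So its $L^1$ norm is $\lesssim H^{-2}\nu(P)\nu(P')$. By (19), this case is negligible.

\st{Case 2: at least half of $J$ is irregular for one of the cells, say $P$.} The integral over $J$ is $\lesssim q^{(0)}_J(P')\nu(P)\nu(P')/|\Delta|$. By (10), this is
$$
\lesssim\nu(P)\int_{\{t\in J\text{ irregular for }P\}}\frac{q^{(1)}(P',t)\,\nu(P')}{\rho}\,dt.
$$
For fixed $P$ and $t$, the sum over $P'$ of the integrands is $\lesssim D$ by (2). So this case contributes $\lesssim nD\|\nu\|/H$.

Thus $Z(q)$ is negligible.

\sect{X. Progressions seldom turn}

Let $X$ be a structured piece at scale $w_0$ in a cell of side $\ell$, and let $\A$ be its progression. Let $N(s)$ be the largest size of an $s$-separated subset of $\A$. The linear growth of $\nu$ gives
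$$
N(s)\gtrsim e^{-L_0}\ell/s\qquad(s\ge w_0). \eqno(20)
$$
Put $W=2^{20L_0}$. Call a scale $s\in[w_0,\ell]$ \emph{critical} if $N(s)\le W\ell/s$.

A \emph{run} is an interval of scales $[s_-,s_+]\subset[w_0,\ell]$ such that $s_+$ is critical and all the vectors $v\in\A-\A=2\A$ with $s_-<|v|\le s_+$ make an angle at most $1/W$ with one line.

\st{Progression Lemma:} {\it The critical scales are covered by $O(L_0^2)$ disjoint runs.}

\st{Proof:} Let $s_+$ be the largest critical scale not yet covered, and take $s_-$ as small as possible. (The choice $s_-=s_+$ is always allowed.) Repeat until all critical scales are covered. On a run,
$$
N(s)\lesssim(s_+/s)N(s_+)\le W\ell/s. \eqno(21)
$$

Only $O(L_0)$ of these runs have $s_-<W^{40}w_0$. Consider any other run. For each scale $s$ in it, (20) at $s/W^2$ and (21) at $s$ produce a vector $v_s\in2\A$ with $s/W^2\le|v_s|\le s$. By the minimality of $s_-$, two vectors of $2\A$ with lengths in $(s_-/2,s_+]$ span lines at an angle greater than $1/W$. Join them by the chain of the intermediate $v_s$, which has $O(n)$ links. We find a scale $s$ in the run and vectors $v,v'\in2\A$ with
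$$
|v|,|v'|\le s,\qquad|\det(v,v')|\ge s^2W^{-6}.
$$
Call such an $s$ a \emph{turning scale}. It suffices to show that if $s_1>\dots>s_T$ are turning scales with $s_i\ge W^{40}s_{i+1}$, where $s_{T+1}=w_0$, then $T\lesssim L_0$.

Put $m=W^{20}$. With $v,v'$ the vectors for $s_i$, let
$$
Y_i=\{jv+j'v':0\le j,j'<m\}.
$$
This is an $s_iW^{-6}$-separated subset of $4m\A\cap B(0,2ms_i)$ with $m^2$ points. Next, (21) gives $N(s_iW^{-7})\lesssim W^{15}\ell/s_i$. So by (20) and the pigeonhole principle there is a $10ms_{i+1}$-separated set
$$
X_i\subset2\A\cap B(0,s_iW^{-7}),\qquad|X_i|\ge W^{-16}\frac{s_i}{ms_{i+1}}.
$$
Finally, by (20) there is a $10ms_1$-separated set $X_0\subset\A$ with $|X_0|\ge W^{-16}\ell/(ms_1)$.

All the sums in $X_0+Y_1+X_1+\dots+Y_T+X_T$ are distinct, because the separation of each set exceeds the total diameter of the later ones. The number of these sums is at least
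$$
m^{T-1}W^{-16(T+1)}\,\ell/w_0=W^{4T-36}\,\ell/w_0.
$$
They lie in $j\A$ with $j=7mT\le W^{21}$. For a proper progression, $|j\A|\le j^{L_0}|\A|\le W^{21L_0}e^{L_0}\ell/w_0$. Hence $T\lesssim L_0$. \hfill$\square$

\medskip
At a scale $s$ that is not critical, the piece $X$ is very sparse. Indeed, for any disc $B$ of radius $4s$ we have $|\A\cap B|\,N(s)\lesssim|2\A|\le2^{L_0}|\A|$. Each point of $\A$ accounts for mass $O(Mw_0)$. So for every square $Q$ of side $s$,
$$
\nu(X\cap Q)\lesssim e^{2L_0}W^{-1}Ms. \eqno(22)
$$

\sect{XI. Estimation of $Y$}

{\bf Reduction to a linear estimate.} The function $w(z)$ takes at most $n+1$ values. Split the set of values in halves repeatedly. This writes $\{w(z)<w(z')\}$ as a disjoint union of $O(\log n)$ families of products $U\times V$. The set $\{w(z)=w(z')\}$ is one more such family. In each family the sets $U$ are disjoint unions of level sets of $w(\cdot)$, and the sets $V$ are disjoint too. On $U\times V$ we have $w_*=w(z)$. By symmetry, it is enough to treat one family.

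We treat $\chi_a$ and $\chi_b$ separately. For $r\in\{a,b\}$, the number $\chi_r(y-y')$ is the probability that $z,z'$ lie in the same strip $S$ of a randomly shifted partition into strips of height $r$. Fix the partition. Let $Q$ run over the dyadic squares of side $a$. We have to bound the sum over $(U,V,S,Q)$ of
$$
\int_0^1\!\!\int_{U'}f(z,t)\,\bigl[(k_{w(z)}-k_\rho)*F_t\bigr](\pi_tz)\,d\nu(z)\,dt, \eqno(23)
$$
where $U'=U\cap S\cap Q$ and $F_t=\pi_t\bigl(f(\cdot,t)\,\nu|V\cap S\cap5Q\bigr)$.

Put $\wt F(t,u)=\om^{-1}F_t([u-\om,u+\om])$. By (2) and (4),
$$
\wt F\lesssim D,\qquad\sum_{U,V,S,Q}\|\wt F\|_{L^2(dt\,du)}^2\lesssim B_{a,\om}(f)\lesssim\EE.
$$
The expression in brackets in (23) is at most $\Phi(z,t)=2\sup_{w\ge\om}(k_w*F_t)(\pi_tz)\lesssim D$ in modulus. Moreover, $\Phi$ is dominated by the Hardy--Littlewood maximal function of $\wt F(t,\cdot)$ at any point within $\om$ of $\pi_tz$. So (2) gives $\iint f\Phi^2d\nu\,dt\lesssim D\|\wt F\|_2^2$. Now
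$$
|f-p_a|\le2\sqrt f\,|\sqrt f-\sqrt{p_a}|+|\sqrt f-\sqrt{p_a}|^2.
$$
By (3), replacing $f(z,t)$ with $p_a(z,t)$ in all the integrals (23) costs $O(\sqrt{D\s\EE}+D\s)$ in total.

On $Q$ the factor $p_a\le1$ depends only on $t$, so we absorb it into $F_t$. Then (23) becomes
$$
\int_{U'}\sum_{w(z)\le w<\rho}R_w(z)\,d\nu(z),\qquad\text{where}\quad R_w(z)=\int_0^1(\psi_w*F_t)(\pi_tz)\,dt. \eqno(24)
$$
Let $U^*$ be the union of $U'$ and the removed pieces that meet it. A piece meets at most two of the sets $U'$, so $\sum\nu(U^*)\le3\|\nu\|$. By the Cauchy inequality, the next lemma shows that $|Y|$ is acceptable.

\st{Lemma:} {\it The modulus of {\rm(24)} is at most $L\,(M\nu(U^*))^{1/2}\|\wt F\|_2+CnH^{-1}D\nu(U')$.}

\st{Proof:} {\bf A maximal function.} For $T\subset[0,1)$, define $R_w^T$ like $R_w$, but integrating over $T$ only. Its Fourier transform at $(\xi,-t\xi)$ is $1_T(t)\wh\psi_w(\xi)\wh F_t(\xi)/|\xi|$. By Plancherel's theorem and the Sobolev inequality on discs of radius $5w$,
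$$
\int_\C\ \sup_{|\zeta-z|\le5w}|R_w^T(\zeta)|^2\,dx\,dy\lesssim w\int_T\int_\R\min(|w\xi|,|w\xi|^{-4})\,|\wh F_t(\xi)|^2\,d\xi\,dt.
$$
Let $r_w^2$ be the last double integral for $T=[0,1)$. Then
$$
\sum_{w\ge\om}r_w^2\lesssim\iint(1+\om^2\xi^2)^{-2}|\wh F_t(\xi)|^2\,d\xi\,dt\lesssim\|\wt F\|_2^2.
$$

Let $\mathcal T$ consist of $[0,1)$ and the complements in $[0,1)$ of intervals with endpoints in $H^{-1}\Z$. Let $R_w^*(z)$ be the supremum of the averages of $|R_w^T|$, taken over $T\in\mathcal T$ and over the segments of length at most $H^2w$ that pass within distance $w$ of $z$. In particular $|R_w|\le R^*_w$.

Each $T\in\mathcal T$ is a union of $O(\log n)$ dyadic intervals of length at least $1/H$. So the function $\sup_T\sup_{|\zeta-z|\le5w}|R^T_w(\zeta)|$ has $L^2$ norm at most $Lw^{1/2}r_w$. Its maximal function from (D), with eccentricity $CH^2$, dominates $R_w^*(z)$ at every point within $w$ of $z$. Consequently, if a set $Y'$ has $\nu$-mass at most $M'w$ in each dyadic square of side $w$, then
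$$
\int_{Y'}(R_w^*)^2\,d\nu\le LM'r_w^2. \eqno(25)
$$

Now we divide the pairs $(z,w)$ that occur in (24) into three classes.

\st{Sparse pairs.} These occur only for deep steps. They are the pairs for which either the dyadic square of side $w$ containing $z$ lies in no cell, or $z$ lies in a removed piece for which $w$ is not critical. By the maximality of the cells and by (22), we can use (25) with $M'\lesssim M/H$. So these pairs contribute at most $L(nM\nu(U')/H)^{1/2}\|\wt F\|_2$.

\st{Occasional pairs.} For a deep step, these are the non-sparse pairs for which $w$ equals the side of the cell, or lies within a factor $H^3$ of an end of one of the runs of the piece containing $z$. For a short step, all pairs belong to this class. By the Progression Lemma, each $z$ has at most $L$ such scales. By (25) and the Cauchy inequality, they contribute at most $L(M\nu(U'))^{1/2}\|\wt F\|_2$.

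\st{Flat pairs.} For the remaining pairs, $z$ lies in a removed piece $X$, and $H^3s_-\le w\le s_+/H^3$ for one of its runs. Let $\mathbf e$ be a unit vector along the line of that run. Since $s_+$ is critical, we can cut $X\cap U'$ into $O(W\ell/s_+)$ parts of diameter at most $s_+/2$. Let $\la$ be the restriction of $\nu$ to one part. Any two points of this part satisfy
$$
\dist(z-z',\R\mathbf e)\lesssim s_-+|z-z'|/W. \eqno(26)
$$

Project $\la$ by $z\mapsto u=z\cdot\mathbf e$. Let $\la_s$ be the density obtained by averaging the projection over dyadic intervals of length $s$. By (26), $\la_{s_-}\lesssim M$. On each dyadic interval of length $2s$ we have $|\la_s-\la_{2s}|=d_s\la_{2s}$ with a constant $d_s\le1$. We regard $d_s$ as a function of $z$. The usual entropy estimate gives
$$
\sum_{s_-\le s<s_+}\int d_s^2\,d\la\lesssim\int\la_{s_-}\log\la_{s_-}\,du-\int\la_{s_+}\log\la_{s_+}\,du\le\|\la\|\log\frac{CMs_+}{\|\la\|}.
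$$
By concavity, and since $\nu(X)\ge e^{-L_0}M\ell$, the sum over the parts is $\lesssim L_0\nu(X)$. Summing also over the runs and the pieces, we get
$$
\sum\int d_s^2\,d\la\le L\,\nu(U^*). \eqno(27)
$$

Choose $T\in\mathcal T$ so that $|\pi_t\mathbf e|\ge1/H$ on $T$ and $|[0,1)\setminus T|\lesssim1/H$. We now make three changes in $\int R_w\,d\la$, each at the cost $O(D\|\la\|/H)$.

First, replace $R_w$ by $R_w^T$.

Second, by (26), the points of our part lying over a dyadic interval $I$ of length $H^2w$ are within $w/H$ of a line parallel to $\mathbf e$. Let $R(u)$, $u\in I$, be the restriction of $R_w^T$ to that line. Since $|\nabla R_w^T|\lesssim D/w$, we may replace the integral by $\int R\,\la_{w/H}\,du$.

Third, $\psi_w*F_t$ has a primitive of size $O(Dw)$, and $|\pi_t\mathbf e|\ge1/H$ on $T$. So $|\int_IR\,du|\lesssim HDw=D|I|/H$, and we may subtract $\int R\,\la_{H^2w}\,du$.

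What is left is
$$
\Bigl|\int R\,(\la_{w/H}-\la_{H^2w})\,du\Bigr|\le\sum_{w/H\le s<H^2w}\int d_s\,R^*_w\,d\la.
$$
Each $w$ meets $O(\log n)$ values of $s$ here, and conversely. For fixed $w$ the measures $\la$ involved live on disjoint sets, because the runs of a piece are disjoint. By the Cauchy inequality, (25) and (27), the total is at most $L(M\nu(U^*))^{1/2}\|\wt F\|_2$. The three changes cost $O(nH^{-1}D\nu(U'))$ altogether. \hfill$\square$

\medskip
The three facts of Section VI are now proved. So are the Superadditivity Lemma and the Curvature Theorem.

\sect{XII. The proof of the Main Theorem}

After a rotation, $\pi_t\mu$ is not singular for a set of $t\in[0,1)$ of positive measure. The centered Hardy--Littlewood maximal function $\mathcal M(\pi_t\mu)$ is finite Lebesgue almost everywhere. So for some $D$ the Borel set
$$
G=\{(z,t):\mathcal M(\pi_t\mu)(\pi_tz)\le D\}
$$
has positive $\mu\times dt$ measure. For every $t$, the measure $\pi_t(\mu|G^t)$ has density at most $D$.

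Choose a set of positive $\mu$-measure on which $|G_z|>0$ and $(*)$ holds uniformly, with one exponent $\alpha$. Let $\eta$ be given by the Curvature Theorem for $\e=\alpha/2$. By the Lebesgue density theorem, each $z$ in this set has a dyadic interval $J$ with $|G_z\cap J|\ge(1-\eta)|J|$. There are only countably many intervals. So a single $J=[t_0,t_0+|J|)$ serves all points of a compact subset $F$ with $\mu(F)>0$.

The linear map $(x,y)\mapsto(x-t_0y,|J|y)$ turns $J$ into $[0,1)$. It changes growth and curvature only by bounded factors. So we may assume that $J=[0,1)$. The measure $\mu'=\mu|F$ satisfies $\mu'(B(z,r))\le Cr\log^{-\alpha}\frac1r$ for all $z$ and all small $r$.

Let $n$ be a large power of $2$. Cover the plane by squares of side $4\cdot2^{-n}$ with bounded overlap, so that every triple of diameter at most $2^{-n}$ lies in one of them. The restriction of $\mu'$ to such a square has linear growth with constant $M\le Cn^{-\alpha}\le D$. Dilate the square to unit size and multiply the measure by the same factor. This preserves $M$ and $D$. The Curvature Theorem, with $2n$ in place of $n$, now gives
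$$
\iiint_{2^{-2n}<\diam\le2^{-n}}c^2\,d\mu'\,d\mu'\,d\mu'\le Cn^{\alpha/2}\,n^{-\alpha}D\,\|\mu'\|.
$$
These bounds are summable over the powers of $2$, and the large triples contribute a finite amount. So $c^2(\mu')<\infty$, and $\gamma(F)>0$ by (A). \hfill$\square$

\bigskip\bigskip
\centerline{\bf References}
\medskip
{\parindent0pt\parskip4pt

[CDD] A. Chang, D. D\k{a}browski, G. Del Nin, Favard length of non-homogeneous random disc-like Cantor sets, arXiv:2609.33557.

[CT] A. Chang, X. Tolsa, Analytic capacity and projections, J. Eur. Math. Soc. 22 (2020), 4121--4159.

[Co] A. C\'ordoba, The Kakeya maximal function and the spherical summation multipliers, Amer. J. Math. 99 (1977), 1--22.

[D] D. D\k{a}browski, Favard length and quantitative rectifiability, arXiv:2408.03919.

[DV] D. D\k{a}browski, M. Villa, Analytic capacity and dimension of sets with plenty of big projections, Trans. Amer. Math. Soc. 378 (2025).

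[Da] G. David, Unrectifiable $1$-sets have vanishing analytic capacity, Rev. Mat. Iberoamericana 14 (1998), 369--479.

[DZ] S. Dyatlov, J. Zahl, Spectral gaps, additive energy, and a fractal uncertainty principle, Geom. Funct. Anal. 26 (2016), 1011--1094.

[Ho] M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, Ann. of Math. 180 (2014), 773--822.

[JM] P. Jones, T. Murai, Positive analytic capacity but zero Buffon needle probability, Pacific J. Math. 133 (1988), 99--114.

[MU] C. Marshall, I. Uriarte-Tuero, The Favard length of the four-corner Cantor set, arXiv:2612.32861.

[Ma] P. Mattila, Smooth maps, null-sets for integralgeometric measure and analytic capacity, Ann. of Math. 123 (1986), 303--309.

[Me] M. Melnikov, Analytic capacity: a discrete approach and the curvature of measure, Mat. Sb. 186 (1995), no. 6, 57--76.

[NPV] F. Nazarov, Y. Peres, A. Volberg, The power law for the Buffon needle probability of the four-corner Cantor set, St. Petersburg Math. J. 22 (2011), 61--72.

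[NTV] F. Nazarov, S. Treil, A. Volberg, The $Tb$-theorem on non-homogeneous spaces that proves a conjecture of Vitushkin, CRM preprint 519; arXiv:1401.2479.

[No] R. Novikov, An inversion formula for the attenuated X-ray transformation, Ark. Mat. 40 (2002), 145--167.

[Sa] T. Sanders, On the Bogolyubov--Ruzsa lemma, Anal. PDE 5 (2012), 627--655.

[TV] T. Tao, V. Vu, Additive Combinatorics, Cambridge University Press, 2006.

[T1] X. Tolsa, On the analytic capacity $\gamma_+$, Indiana Univ. Math. J. 51 (2002), 317--343.

[T2] X. Tolsa, Painlev\'e's problem and the semiadditivity of analytic capacity, Acta Math. 190 (2003), 105--149.
\par}
\end{document}
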